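\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}

\title{Hypergraph Maximal Independent Set\\ in Nearly Linear Work and Polylogarithmic Span}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding a maximal independent set (MIS) is one of the basic problems of parallel computing. For graphs, algorithms with polylogarithmic span have been known since the 1980s. Whether hypergraphs admit such an algorithm was asked by Karp and Ramachandran and by Beame and Luby in 1990. For inputs of size $M$, the best earlier span bounds that we know of are $(\log M)^{O(2^{\rho})}$ when edges have at most $\rho$ vertices, and $\exp(O(\log M/\log\log M))$ in general.

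We show that hypergraph MIS is in $\mathsf{RNC}$. On every hypergraph, our algorithm takes $O(M\log^5 M)$ work and $O(\log^7 M)$ span with high probability. Its output is exactly that of the sequential greedy algorithm on a random vertex order. We start from the Cordon Algorithm, which Ding, Gu, and Sun designed for dynamic programming, and add a step that repairs the tentative values beyond the cordon. The analysis rests on a new stability property of the random greedy process. The same method finds minimal set covers, and gives a distributed hypergraph MIS algorithm with small messages and polylogarithmically many rounds.
\end{abstract}

\section{Introduction}\label{sec:intro}

The maximal independent set (MIS) problem has been a test case for parallel algorithms since Karp and Wigderson~\cite{KW85}, Luby~\cite{Luby86}, and Alon, Babai, and Itai~\cite{ABI86} solved it on graphs in polylogarithmic time. This paper gives an algorithm with \defn{polylogarithmic span} and \defn{nearly linear work} for arbitrary hypergraphs.

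A hypergraph consists of a set $V$ of $n$ vertices and a list of nonempty subsets of $V$, called edges. Its \defn{size} is $M=n+\sum_e|e|$, and its \defn{rank} $\rho$ is the largest size of an edge. A set of vertices is \defn{independent} if no edge is a subset of it, and \defn{dependent} otherwise. An MIS is an independent set to which no vertex can be added. Sequentially the problem is easy: the \defn{greedy} algorithm scans the vertices and accepts each one that keeps the accepted set independent.

The parallel complexity of the problem has resisted a long line of work. Karp and Ramachandran~\cite{KR90} and Beame and Luby~\cite{BL90} asked whether it is in $\mathsf{NC}$ or $\mathsf{RNC}$, and the question is restated in~\cite{BGHS14,Harris19}. The difficulty is that accepting a vertex shrinks the edges that contain it. In a graph, degrees only fall as an algorithm proceeds. In a hypergraph, large edges turn into small ones, and new conflicts keep appearing. The known analyses track this movement separately for every edge size, and their bounds are at least doubly exponential in the rank.

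Our starting point is the Cordon Algorithm of Ding, Gu, and Sun~\cite{DGS24}. It parallelizes a sequential dynamic program by giving many states tentative values at once. A \emph{sentinel} marks each state whose value would be changed by another tentative state, and the states that precede all sentinels are final. Batches of geometrically growing length keep the work low. We apply this idea to the greedy algorithm on a random vertex order.

Two more ingredients are needed. The first is algorithmic. The first sentinel may come very early, so we keep the tentative values beyond it and improve them over several rounds. Before they are used, we \defn{repair} them, so that every vertex is tested against an independent set. The second is a \defn{stability lemma}. Suppose that the current greedy set is replaced by any independent set that differs from it in $d$ recent decisions. We show that this changes the outcome for at most an $\tilde O(d/u)$ fraction of the remaining vertices, where $u$ is the distance to the nearer end of the order and $\tilde O$ hides factors polylogarithmic in $M$. The proof does not count edges of different sizes. It uses the fact that, given the set of accepted vertices, each of them is at least as likely to have come early as late.

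Together these give $O(r^2\log^5M)$ span and $O(rM\log^4M)$ work, where $r=O(\min\{\rho,\log M\})$ (Theorem~\ref{thm:main}). Hence hypergraph MIS is in $\mathsf{RNC}$, which answers the randomized form of the question. To the best of our knowledge, this is the first polylogarithmic bound for general hypergraphs, even with arbitrary polynomial work. Section~\ref{sec:other} draws consequences for set cover and for distributed computing.

\paragraph{Related Work.}
Karp, Upfal, and Wigderson~\cite{KUW88} find an MIS of any independence system in $O(\sqrt n)$ expected rounds of oracle queries, which gives $\tilde O(\sqrt n)$ span for hypergraphs. Rank three was treated in~\cite{BL90,DKK92}. Kelsen~\cite{Kelsen92} showed that an algorithm of Beame and Luby takes roughly $(\log n)^{\rho!}$ time for constant $\rho$. {\L}uczak and Szyma\'nska~\cite{LS97} gave an $\mathsf{RNC}$ algorithm for linear hypergraphs, in which two edges share at most one vertex. Bercea, Goyal, Harris, and Srinivasan~\cite{BGHS14} reduced the rank by sampling, and obtained $n^{o(1)}$ time when the number of edges is at most slightly superpolynomial. The closest earlier result is due to Harris~\cite{Harris19}. He obtained $(\log M)^{O(2^\rho)}$ time for rank $\rho$ and $\exp(O(\log M/\log\log M))$ time in general, both deterministically.

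On graphs, Blelloch, Fineman, and Shun~\cite{BFS12} showed that the random greedy MIS can be computed in polylogarithmic span, and Fischer and Noever~\cite{FN18} sharpened the analysis. Our Lemma~\ref{lem:hazard} adapts the degree reduction argument of~\cite{BFS12}, and Lemma~\ref{lem:thin} is a form of the rank reduction of~\cite{BGHS14}. Guessing in parallel and keeping a verified prefix also appears in~\cite{KUW88,AGR24}. Liu and Yin~\cite{LY22} simulate Markov chains by recomputing all updates until a fixed point is reached, under an assumed bound on influences. Lemma~\ref{lem:converge} follows the same pattern, with our stability lemma in place of that assumption. The stability lemma itself can be viewed as an analogue, for the greedy process, of the sensitivity bound for CNF formulas of Paturi, Pudl\'ak, and Zane~\cite{PPZ97}.

\section{Model and Framework}\label{sec:model}

We work in the binary fork-join model with shared memory. The \defn{work} of a computation is its number of operations, and its \defn{span} is the length of its longest chain of dependent operations. Reductions and prefix sums on $N$ items take $O(N)$ work and $O(\log N)$ span, and sorting takes $O(N\log N)$ work and $O(\log^2N)$ span. Logarithms have base two. We assume that there is at least one edge, so $M\ge2$. A bound holds \defn{with high probability} (whp) if, for any fixed $a$, the constants can be chosen so that it fails with probability at most $M^{-a}$.

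\subsection{Basic Concepts in the Greedy Algorithm}

Let $\pi_1,\dots,\pi_n$ be an order of the vertices, and let $V_i=\{\pi_1,\dots,\pi_i\}$. The \defn{position} of $\pi_i$ is $i$. An edge \defn{ends} at the largest position of its vertices. The greedy algorithm computes $G_0=\emptyset$ and
\[
G_{i+1}=\begin{cases}G_i\cup\{\pi_{i+1}\}&\text{if this set is independent,}\\ G_i&\text{otherwise.}\end{cases}
\]
The set $G_n$ is an MIS, and $G_i=G_n\cap V_i$. For an independent set $S$, let
\[
A(S)=\{v\notin S: S\cup\{v\}\text{ is independent}\}
\]
be the set of \defn{addable} vertices. If $S\subseteq S'$ are independent, then $A(S')\subseteq A(S)$. Also, $A(G_i)$ is disjoint from $V_i$, because a rejected vertex never becomes addable again.

\subsection{Our Framework: Cordons with Repair}\label{sec:framework}

We cut the positions into consecutive \defn{batches} and process them in order. Consider the batch $(k,k+b]$, and suppose that $G_k$ is known. We maintain a \defn{tentative set} $T\subseteq V_{k+b}\setminus V_k$ of vertices that we currently expect to be accepted.

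\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item Set $T=\emptyset$.
\item For every $i\in[k,k+b)$, compute a \defn{repaired set} $J_i$. This is an independent set with
\[
G_k\subseteq J_i\subseteq G_k\cup(T\cap V_i),
\]
and it must equal $G_k\cup(T\cap V_i)$ whenever that set is independent.
\item Let $T'=\{\pi_{i+1}: i\in[k,k+b)\text{ and }J_i\cup\{\pi_{i+1}\}\text{ is independent}\}$.
\item Put a \defn{sentinel} at every position where $T'$ and $T$ differ. The first sentinel is the \defn{cordon}.
\item If there is no sentinel, finish the batch with the set $G_k\cup T$. Otherwise set $T=T'$ and return to Step 2.
\end{enumerate}

One pass through Steps 2--5 is a \defn{round}. A position of the batch is \defn{wrong} in $T$ if its vertex belongs to exactly one of $T$ and $G_n$.

\begin{theorem}\label{thm:correct}
For every order $\pi$, the cordon is the first wrong position of $T$, and there is no sentinel if no position is wrong. After $j$ rounds, none of the first $j$ positions of the batch is wrong. Hence the batch finishes within $b+1$ rounds, with the set $G_{k+b}$.
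\end{theorem}
\begin{proof}
Let $i\in[k,k+b)$, and suppose that $T$ has no wrong position in $(k,i]$. Then $G_k\cup(T\cap V_i)=G_i$ is independent, so $J_i=G_i$, and position $i+1$ is right in $T'$. Thus $T'$ is right up to and including the first wrong position of $T$, and it is right everywhere if there is no such position. All claims follow.
\end{proof}

It remains to choose the batches and the repair so that there are few rounds and each is cheap.

\section{Motivating Examples}\label{sec:examples}

Two small examples explain the changes that we made to the Cordon Algorithm. They are not used in the proofs.

\paragraph{Keeping the Values Beyond the Cordon.}
Let the hypergraph be a perfect matching, and tentatively accept every addable vertex. The first mistake occurs when both ends of some edge have appeared. In a random order this takes about $\sqrt n$ positions. An algorithm that restarts from the cordon therefore needs about $\sqrt n$ rounds. Yet the mistakes in this example have nothing to do with each other, and they could all be corrected at once.

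\paragraph{Repairing the Tentative Set.}
Fix two vertices $x$ and $y$, and let the edges be $\{x,y,v\}$ for all other vertices $v$. Once some such $v$ is final, either of $x$ and $y$ can be accepted, but not both. A tentative set that contains both would reject every later vertex. So one mistake can cause very many new ones. Such a mistake is also easy to see, because the tentative set already contains an edge. Lemma~\ref{lem:stable} shows that this is a general rule: whp, a few recent mistakes can affect many vertices only if they have already made the set dependent.

\section{Parallel Hypergraph MIS}\label{sec:mis}

\subsection{Preliminaries}

For a sufficiently large constant $C\ge10$, let
\[
\kappa=\lceil C\log M\rceil,\qquad r=\min\{\rho,2\kappa\},\qquad h=\lfloor\log n\rfloor+1 .
\]
All our failure probabilities will be $M^{O(1)}2^{-\kappa}$, with an exponent that does not depend on $C$. Apart from standard parallel primitives and tail bounds, we use one known result.

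\begin{fact}[Luby~\cite{Luby86}]\label{fact:luby}
Consider the following procedure on a graph with at most $M$ nodes. In each iteration, every remaining node draws a random priority of $\Theta(\kappa)$ bits, with ties broken by index. The nodes whose priority is smaller than that of all remaining neighbors are selected. They are then deleted together with their neighbors. When no node remains, the selected nodes form an MIS of the graph. With probability at least $1-2^{-\kappa}$, this takes $O(\kappa)$ iterations.
\end{fact}

We apply this procedure to the intersection graph of a family of nonempty sets. The result is a \defn{maximal matching}: a subfamily of disjoint sets whose union meets every set of the family.

\subsection{The Parallel Algorithm}\label{sec:alg}

\subsubsection{Choosing the Batches}
The batch that follows position $k$ has length
\[
\max\Bigl\{1,\Bigl\lfloor\frac{\min\{k,n-k\}}{8r}\Bigr\rfloor\Bigr\}.
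\]
This is a slower version of prefix doubling in the first half of the order, and the reverse of it in the second half.

\begin{lemma}\label{lem:batches}
There are $O(r\log M)$ batches.
\end{lemma}
\begin{proof}
At most $16r$ batches have $\min\{k,n-k\}<8r$. Each other batch has length at least $\min\{k,n-k\}/(16r)$. It either multiplies $k$ by at least $1+1/(16r)$, or multiplies $n-k$ by at most $1-1/(16r)$.
\end{proof}

\subsubsection{Repairing All Prefixes}
Step 2 asks for one repaired set per prefix of the batch. We represent these sets implicitly. The \defn{blocks} of the batch $(k,k+b]$ are its subintervals of the form $(k+a2^\ell,\,k+(a+1)2^\ell]$, for integers $a,\ell\ge0$. Each position lies in at most $h$ blocks. The binary expansion of $i-k$ gives a partition $\cD_i$ of $(k,i]$ into at most $h$ blocks.

For each block $D$, we use Fact~\ref{fact:luby} to compute a maximal matching of the family
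\[
\{\,e\setminus G_k:\ e\text{ is an edge that ends in }D,\ e\subseteq G_k\cup T\,\}.
\]
Let $R_D$ be the union of the sets in this matching. We define
\begin{equation}\label{eq:repair}
J_i=G_k\cup\Bigl((T\cap V_i)\setminus\bigcup_{D\in\cD_i}R_D\Bigr).
\end{equation}
The random priorities are indexed by the batch, the round, the block, the iteration, and the index of the edge in the input. We call them the \defn{coins}. They are independent of each other and of $\pi$. This completes the description of the algorithm.

\begin{lemma}\label{lem:repair}
In every round and for every $i\in[k,k+b)$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The set $J_i$ meets the requirements of Step 2.
\item Let $d$ be the number of wrong positions of $T$ in $(k,i]$. If every edge $e\subseteq V_i$ has $|e\setminus V_k|\le r$, then $|J_i\triangle G_i|\le(1+rh)d$.
\item The sets $T\cap V_i$ and $J_i$ are determined by $\pi_1,\dots,\pi_i$ and the coins.
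\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that $J_i$ contains an edge $e$. Since $G_k$ is independent, $e$ ends in some block $D\in\cD_i$. By maximality, $e\setminus G_k$ meets $R_D$, which contradicts~\eqref{eq:repair}. So $J_i$ is independent. If $G_k\cup(T\cap V_i)$ is independent, the families of all blocks in $\cD_i$ are empty, and nothing is removed.

(b) Let $D\in\cD_i$. No edge is contained in $G_i$, so every set in the matching of $D$ contains a vertex of $(T\cap V_i)\setminus G_i$. The sets are disjoint, so there are at most $d$ of them, and $|R_D|\le rd$. Thus~\eqref{eq:repair} removes at most $rhd$ vertices from a set that differs from $G_i$ in $d$ vertices.

(c) We use induction on the rounds, for all $i$ together. Initially $T$ is empty. The family of a block in $\cD_i$ is determined by $\pi_1,\dots,\pi_i$ and $T\cap V_i$, so these and the coins determine $J_i$. In turn, $T'\cap V_i$ is determined by $J_k,\dots,J_{i-1}$ and $\pi_1,\dots,\pi_i$.
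\end{proof}

Part (c) is the reason for repairing each prefix separately. It ensures that $\pi_{i+1}$ is still a fresh random vertex when it is tested against $J_i$, even though every round uses the same order.

\begin{lemma}\label{lem:cost}
Let $M'$ be $b$ plus the total size of the edges that end in the batch. Whp, every round of the batch takes $O(M'\log^2M)$ work and $O(\log^2M)$ span.
\end{lemma}
\begin{proof}
Only the edges that end in the batch are used. List the $O(M'h)$ triples $(D,x,e)$ such that $e\setminus G_k$ is in the family of $D$ and contains $x$. Sort them into groups by $(D,x)$, and link each triple to a record for $(D,e)$.

We run all matchings together, without building the intersection graphs. In one iteration, each group finds the smallest priority among its remaining sets. A set is selected if it is the smallest in all of its groups. These groups are marked, and every set with a marked group is deleted. This takes $O(M'h)$ work and $O(\log M)$ span. By Theorem~\ref{thm:correct}, the whole algorithm computes only $M^{O(1)}$ matchings, so whp each needs $O(\kappa)$ iterations.

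Afterwards, $x\in R_D$ if and only if the group $(D,x)$ exists and is marked. So we can test whether $x\in J_i$ with at most $h$ binary searches. Since $J_i$ is independent, Step 3 rejects $\pi_{i+1}$ exactly when some edge that ends at $i+1$ has all its other vertices in $J_i$. This needs $O(M')$ membership tests in total, which run in parallel.
\end{proof}

\subsection{Theoretical Analysis}\label{sec:analysis}

We state the main result first, and prove it in the rest of this section.

\begin{theorem}\label{thm:main}
Given a hypergraph of size $M$ and rank $\rho$ and an order $\pi$, the algorithm always returns the greedy MIS for $\pi$. If $\pi$ is uniformly random, then whp it takes $O(rM\log^4M)$ work and $O(r^2\log^5M)$ span, where $r=O(\min\{\rho,\log M\})$. In particular, an MIS of any hypergraph can be found in $O(M\log^5M)$ work and $O(\log^7M)$ span whp, and the problem is in $\mathsf{RNC}$.
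\end{theorem}

From now on $\pi$ is uniformly random. The next four lemmas concern only the sequential process. The first says that a set $Z$ cannot conflict with many addable vertices for a long time and still be compatible with the greedy set.

\begin{lemma}\label{lem:hazard}
Fix positions $\sigma<k$, a set $Z\subseteq V$, and $N>0$. Let $\cH(Z,N)$ be the event that $G_k\cup Z$ is independent and that $G_\sigma\cup Z\cup\{v\}$ is dependent for at least $N$ vertices $v\in A(G_k)$. Then
\[
\Pr[\cH(Z,N)]\le\exp\Bigl(-N\,\frac{k-\sigma}{n-\sigma}\Bigr).
\]
\end{lemma}
\begin{proof}
For $\sigma\le s\le k$, let $P_s=\{v\in A(G_s):G_\sigma\cup Z\cup\{v\}\text{ is dependent}\}$. This set is determined by $\pi_1,\dots,\pi_s$, is disjoint from $V_s$, and contains $P_k$. If $\pi_{s+1}\in P_s$ for some $s<k$, then $\pi_{s+1}$ is accepted, and $G_k\cup Z$ is dependent. So the event requires $|P_s|\ge N$ and $\pi_{s+1}\notin P_s$ for every $s\in[\sigma,k)$. Given any $\pi_1,\dots,\pi_s$ with $|P_s|\ge N$, the next vertex avoids $P_s$ with probability at most $1-N/(n-s)\le\exp(-N/(n-\sigma))$. Multiplying over $s$ gives the bound.
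\end{proof}

This does not yet exclude a large number of conflicts that have only just been created. The second lemma lets us rule those out. It says that an accepted vertex is unlikely to be recent, even when the whole accepted set is known.

\begin{lemma}\label{lem:age}
Fix positions $p\le\sigma\le k\le i$ with $p<i$, a sequence of $p$ vertices, and sets $Y\subseteq I\subseteq V$. Let $\cE$ be the event that $\pi$ begins with this sequence, $G_i=I$, and $Y\cap V_k=\emptyset$. If $\Pr[\cE]>0$, then every $x\in I\setminus(V_p\cup Y)$ satisfies
\[
\Pr[x\notin V_\sigma\mid\cE]\le\frac{i-\sigma}{i-p}.
\]
\end{lemma}
\begin{proof}
Since $\cE$ is possible, $I$ is independent, $I\cap V_p=G_p$, and $Y\subseteq I\setminus V_p$. The \emph{trace} of $(\pi_{p+1},\dots,\pi_i)$ is the word obtained by replacing every rejected vertex with a blank. We have $G_i=I$ exactly when the trace consists of the vertices of $I\setminus V_p$, once each, and blanks. Let $\omega$ be any word of this form and of length $i-p$. We count the sequences whose trace is $\omega$.

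Let $S_j$ consist of $G_p$ and the vertices that precede the $j$-th blank of $\omega$. Let $U_j$ be the set of vertices $v\notin V_p$ such that $S_j\cup\{v\}$ is dependent. Then $U_1\subseteq U_2\subseteq\cdots$. These sets are disjoint from $I$, because $I$ is independent and contains $S_j$. A sequence has trace $\omega$ if and only if it is obtained by filling the blanks with distinct vertices, the $j$-th of them from $U_j$. Indeed, by induction on the position, these vertices are then rejected and those of $I$ are accepted. Since the sets $U_j$ are nested, the number of such sequences is
\[
W(\omega)=\prod_j\max\{0,\,|U_j|-j+1\}.
\]
Let $W'(\omega)=W(\omega)$ if $\omega$ puts all of $Y$ after position $k$, and let $W'(\omega)=0$ otherwise. Given the first $p$ vertices, all sequences are equally likely. So, conditioned on $\cE$, the trace equals $\omega$ with probability proportional to $W'(\omega)$.

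Now exchange $x$ with the symbol on its left. No set $S_j$ loses an element, so no $U_j$ does. No vertex of $Y$ moves to the left, because $x\notin Y$. Hence $W'$ does not decrease.

Group together the words that become equal when $x$ is deleted. Each group has exactly one word for each position of $x$ in $(p,i]$, and $W'$ is a nonincreasing function of that position. So the last $i-\sigma$ positions carry at most an $(i-\sigma)/(i-p)$ fraction of the weight of each group. Summing over the groups proves the lemma.
\end{proof}

For the next three lemmas, fix a position $k$ with $u=\min\{k,n-k\}\ge8r$, and let
\[
w=\lfloor u/(8r)\rfloor,\qquad p=k-u,\qquad \sigma=k-w .
\]
We have $w\le u/8\le(n-k)/8$ and $n-p\ge2u$. So every $i\in[k,k+w)$ satisfies
\begin{equation}\label{eq:params}
\frac{i-p}{n-p}\le\frac9{16},\qquad
\frac{i-\sigma}{i-p}\le\frac{2w}{u}\le\frac1{4r},\qquad
n-\sigma\le2(n-i).
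\end{equation}
Call such a position $i$ \defn{thin} if every edge with at most one vertex outside $V_i$ has at most $r$ vertices in $V_i\setminus V_p$.

\begin{lemma}\label{lem:thin}
Each $i\in[k,k+w)$ is thin with probability at least $1-M2^{-\kappa}$.
\end{lemma}
\begin{proof}
If $r\ge\rho$ there is nothing to prove, so let $r=2\kappa$. Condition on $V_p$, and let $e$ be an edge with $s$ vertices outside $V_p$. If $e$ violates the condition, then $s-1\ge r$, and some $s-1$ of these vertices all lie in $V_i$. By~\eqref{eq:params}, this has probability at most $s(9/16)^{s-1}\le|e|(9/16)^{2\kappa}\le|e|2^{-\kappa}$. Now sum over the edges.
\end{proof}

Given an independent set $J\subseteq V_i$, call a vertex $v\notin V_i$ \defn{disputed} if exactly one of $J\cup\{v\}$ and $G_i\cup\{v\}$ is independent. Call position $i$ \defn{stable} if it is thin and, for \emph{every} independent set $J$ with $G_k\subseteq J\subseteq V_i$, the number of disputed vertices is at most
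\begin{equation}\label{eq:stable}
\frac{8\kappa}{w}\,(n-i)\,|J\triangle G_i| .
\end{equation}
Whether $i$ is stable is determined by $\pi_1,\dots,\pi_i$.

\begin{lemma}[Stability]\label{lem:stable}
Each $i\in[k,k+w)$ is stable with probability at least $1-17M2^{-\kappa}$.
\end{lemma}
\begin{proof}
We first prove a tail bound for fixed sets $Y,Z\subseteq V$ and a fixed $N>0$. Write $B=G_i\setminus Y$. Let $P(Y,Z)$ be the set of vertices $v\in A(B)$ for which there is an edge $e$ with
\[
e\subseteq B\cup Z\cup\{v\}\qquad\text{and}\qquad|e\cap(B\setminus V_p)|\le r.
\]
Let $e_v$ be the first such edge in the input. Let $\cB(Y,Z,N)$ be the event that
\[
Y\subseteq G_i\setminus V_k,\qquad B\cup Z\text{ is independent},\qquad\text{and}\qquad|P(Y,Z)|\ge N .
\]
We claim that
\begin{equation}\label{eq:tail}
\Pr[\cB(Y,Z,N)]\le2\Pr[\cH(Z,N/2)]\le2\exp\Bigl(-\frac{Nw}{2(n-\sigma)}\Bigr).
\end{equation}
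The second inequality is Lemma~\ref{lem:hazard}.

For the first, note that $B$, $P(Y,Z)$, and the edges $e_v$ are determined by $V_p$ and $G_i$. Hence $\cB(Y,Z,N)$ is a disjoint union of events $\cE$ of the form in Lemma~\ref{lem:age}. Condition on one of them, so that these objects are fixed. Call $v\in P(Y,Z)$ \emph{old} if $e_v\cap B\subseteq V_\sigma$. At most $r$ vertices of $e_v\cap B$ lie outside $V_p$, and none of them is in $Y$. By Lemma~\ref{lem:age} and~\eqref{eq:params}, $v$ fails to be old with conditional probability at most $r\cdot\frac1{4r}=\frac14$. By Markov's inequality, at least half of $P(Y,Z)$ is old with conditional probability at least $1/2$.

Suppose that this happens. Since $Y\cap V_k=\emptyset$, we have $G_k\subseteq B$. Thus $G_k\cup Z$ is independent and $P(Y,Z)\subseteq A(B)\subseteq A(G_k)$. For an old vertex $v$ we have $e_v\cap B\subseteq G_i\cap V_\sigma=G_\sigma$, so $G_\sigma\cup Z\cup\{v\}$ contains $e_v$. Therefore $\cH(Z,N/2)$ occurs. This proves~\eqref{eq:tail}.

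Now suppose that $i$ is thin but some $J$ violates~\eqref{eq:stable}. Let $X=J\setminus G_i$, $Y=G_i\setminus J$, and $d=|X|+|Y|$. Then $d\ge1$ and $Y\subseteq G_i\setminus V_k$. With $B=G_i\setminus Y$, both $B\cup X=J$ and $B\cup Y=G_i$ are independent.

Let $v$ be disputed. It is addable to one of these two sets, so $v\in A(B)$. It is not addable to the other, so $B\cup Z\cup\{v\}$ contains an edge for some $Z\in\{X,Y\}$. This edge has at most one vertex outside $V_i$, and $i$ is thin, so $v\in P(Y,Z)$. One of the two choices of $Z$ accounts for at least half of the disputed vertices. For this choice, $\cB(Y,Z,N_d)$ occurs with
\[
N_d=\frac{4\kappa d\,(n-i)}{w}\ge\frac{2\kappa d\,(n-\sigma)}{w}.
\]
For fixed $X$, $Y$, and $Z$, this has probability at most $2\exp(-\kappa d)\le2\cdot2^{-\kappa d}$ by~\eqref{eq:tail}. There are at most $(2n)^d$ pairs of disjoint sets $(X,Y)$ of total size $d$. So the probability that $i$ is thin but not stable is at most
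\[
\sum_{d\ge1}4\,(2n2^{-\kappa})^d\le16n2^{-\kappa}.
\]
Adding the bound of Lemma~\ref{lem:thin} completes the proof.
\end{proof}

We now return to the algorithm. Let $\Lambda=8\kappa(1+rh)$.

\begin{lemma}\label{lem:converge}
Run the framework on a batch $(k,k+b]$ with $b\le w$. With probability at least $1-18M^22^{-\kappa}$, no position is wrong after $6\Lambda$ rounds.
\end{lemma}
\begin{proof}
For the analysis, let the rounds continue forever. By Theorem~\ref{thm:correct}, a tentative set with no wrong position never changes. Fix the coins. Let $d_j(i)$ be the number of wrong positions in $(k,i]$ after $j$ rounds. Let $\chi_i$ be the indicator that all of $k,\dots,i$ are stable, with $\chi_{k-1}=1$. For $k\le i\le k+b$, define
\[
f_j(i)=\E[\,d_j(i)\,\chi_{i-1}\,].
\]

Let $s\in[k,k+b)$, and condition on $\pi_1,\dots,\pi_s$. This determines $\chi_s$. By Lemma~\ref{lem:repair}(c), it also determines $d_j(s)$ and the set $J_s$ of round $j+1$. Position $s+1$ is wrong after that round if and only if $\pi_{s+1}$ is disputed for $J_s$.

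Suppose that $\chi_s=1$. Since $s$ is thin, Lemma~\ref{lem:repair}(b) gives $|J_s\triangle G_s|\le(1+rh)d_j(s)$. By Lemma~\ref{lem:repair}(a), the bound~\eqref{eq:stable} applies to $J_s$. The vertex $\pi_{s+1}$ is uniform among the $n-s$ vertices outside $V_s$, so it is disputed with probability at most $(\Lambda/w)\,d_j(s)$. Using $\chi_{i-1}\le\chi_s\le\chi_{s-1}$ for $s<i$, and summing over $s$, we get
\[
f_{j+1}(i)\le\sum_{s=k}^{i-1}\frac{\Lambda}{w}\,\E[\,d_j(s)\,\chi_s\,]\le\frac{\Lambda}{w}\sum_{s=k}^{i-1}f_j(s).
\]
We have $f_0\le n$ and $\sum_{t=0}^{a-1}\binom tj=\binom a{j+1}$. By induction on $j$, for $0\le a\le b$,
\[
f_j(k+a)\le n\Bigl(\frac{\Lambda}{w}\Bigr)^j\binom aj\le n\,\frac{\Lambda^j}{j!}.
\]
For $j=6\Lambda$, the inequality $j!\ge(j/3)^j$ gives $f_j(k+b)\le n2^{-j}\le n2^{-\kappa}$. Finally, by Lemma~\ref{lem:stable},
\[
\Pr[d_j(k+b)\ge1]\le f_j(k+b)+\Pr[\chi_{k+b-1}=0]\le n2^{-\kappa}+17nM2^{-\kappa}.\qedhere
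\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The output is correct by Theorem~\ref{thm:correct} and Lemma~\ref{lem:repair}(a). The batch boundaries do not depend on $\pi$. A batch with $\min\{k,n-k\}<8r$ has length one and takes at most two rounds. By Lemma~\ref{lem:converge} and a union bound, whp every other batch takes at most $6\Lambda+1=O(r\log^2M)$ rounds.

Every edge ends in exactly one batch, so the quantities $M'$ of Lemma~\ref{lem:cost} sum to $M$. The total work is therefore $O(r\log^2M)\cdot O(M\log^2M)$. By Lemma~\ref{lem:batches}, the span is $O(r\log M)\cdot O(r\log^2M)\cdot O(\log^2M)$. Grouping the edges by the position at which they end takes one sort. A uniformly random order can be generated by sorting random $\kappa$-bit keys, and redrawing all keys if two coincide. Both steps fit within the bounds.
\end{proof}

\section{Other Problems and Models}\label{sec:other}

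\subsection{Minimal Covers and Prime Implicants}

In the following, ``minimal'' means minimal under inclusion.

\begin{corollary}
On inputs of size $M$, each of the following can be found in $O(M\log^5M)$ work and $O(\log^7M)$ span whp:
\begin{enumerate}[label=(\alph*)]
\item a minimal hitting set of a family of nonempty sets;
\item a minimal subcover of a given set cover;
\item a prime implicant of a CNF formula that is contained in a given satisfying assignment.
\end{enumerate}
\end{corollary}
\begin{proof}
A set meets every edge if and only if its complement is independent, which gives (a). For (b), take one vertex for each set and, for each element, one edge consisting of the sets that contain it. Then apply (a). For (c), first delete the clauses that contain a variable and its negation. A set of true literals now implies the formula if and only if it meets every clause. So we restrict each clause to its true literals and apply (a).
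\end{proof}

\subsection{Distributed Hypergraph MIS}

Consider the \textsf{CONGEST} model on the incidence graph of the hypergraph. Every vertex and every edge is a processor that knows $M$ and has an $O(\log M)$-bit identifier. In one \emph{communication step}, $O(\log M)$ bits can be sent between each edge and each of its vertices. Kuhn and Zheng~\cite{KZ18} gave a polylogarithmic \textsf{CONGEST} algorithm for linear hypergraphs. Our framework handles all hypergraphs.

\begin{theorem}
In this model, an MIS of any hypergraph can be computed whp in $O(\log^7M)$ communication steps.
\end{theorem}
\begin{proof}
Only two parts of our algorithm are global: computing positions, and testing whether a sentinel exists. We replace the first by random labels and the second by a fixed number of rounds. Take $r=2\kappa$ and $h=\kappa$. Lemma~\ref{lem:thin} holds for this $r$ regardless of the rank.

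Each vertex draws a uniform label from $\{1,\dots,Q\}$, where $Q=2^\kappa$. Whp the labels are distinct. Given that they are distinct, and given the set of labels, they induce a uniformly random order $\pi$. Let $\theta_0=0$ and
\[
\theta_{j+1}=\theta_j+\max\Bigl\{1,\Bigl\lfloor\frac{\min\{\theta_j,Q-\theta_j\}}{200r}\Bigr\rfloor\Bigr\}
\]
until $Q$ is reached. Batch $j$ consists of the vertices with labels in $(\theta_j,\theta_{j+1}]$. As in Lemma~\ref{lem:batches}, there are $O(r\kappa)$ batches. The blocks are now dyadic intervals of labels, counted from $\theta_j$. A vertex with label $t$ uses the partition of $(\theta_j,t-1]$ into at most $h$ blocks. We run $6\Lambda$ rounds on each batch.

Once the set of labels is fixed, the batches and blocks are fixed intervals of positions, and each prefix of a batch has a fixed partition into at most $h$ blocks. This is all that Lemmas~\ref{lem:repair} and~\ref{lem:converge} use about the blocks. It remains to check the batch lengths.

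Let batch $j$ occupy the positions $(k,k+b]$, and let $\mu=n\min\{\theta_j,Q-\theta_j\}/Q$. The variables $k$ and $n-k$ are binomial with mean at least $\mu$, and $b$ is binomial with mean at most $1+\mu/(200r)$. A binomial variable reaches a value $t$ of at least six times its mean with probability at most $2^{-t}$. So whp
\[
b\le\max\{\kappa,\ 6+6\mu/(200r)\}.
\]
If $\mu<200r\kappa$, then $b\le12\kappa\le6\Lambda$, and Theorem~\ref{thm:correct} shows that the batch is computed correctly. Otherwise, a Chernoff bound gives $u=\min\{k,n-k\}\ge\mu/2$ whp. Then $u\ge8r$ and $b\le\mu/(16r)\le u/(8r)$, so Lemma~\ref{lem:converge} applies. These conditions depend only on the set of labels. Hence whp all batches are correct.

We run each matching for $O(\kappa)$ iterations. The vertex $x$ plays the role of all groups $(D,x)$ in the proof of Lemma~\ref{lem:cost}. An edge takes part in $O(\kappa)$ matchings, so one iteration of all matchings takes $O(\kappa)$ communication steps. For Step 3, each edge sends the label of its last vertex to its other vertices. Each of them replies whether it belongs to the corresponding repaired set, and the edge reports the result to its last vertex. A round thus takes $O(\kappa^2)$ steps, and the total is $O(r\kappa)\cdot6\Lambda\cdot O(\kappa^2)=O(\log^7M)$.
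\end{proof}

\section{Conclusion and Future Work}

We showed that the random greedy MIS of any hypergraph can be computed in nearly linear work and polylogarithmic span. Sentinels certify that the result agrees with the sequential algorithm. The repair step keeps the tested sets independent, and the stability lemma then shows that mistakes die out quickly.

Several questions remain. The main one is whether hypergraph MIS is in deterministic $\mathsf{NC}$. Our proof uses the exact distribution of the random order, and we do not know how to derandomize it. Second, we have not optimized the logarithmic factors, and it would be useful to reach $O(M)$ work. Finally, our analysis depends on the repair step. It does not decide whether the simpler permutation algorithm proposed by Beame and Luby~\cite{BL90} also finishes in polylogarithmically many rounds.

\end{document}
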